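# Commutative modular group algebras determine their groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a field of characteristic $p$, and let $G$ be an abelian group whose torsion subgroup is a $p$-group. We prove that the algebra $FG$ determines $G$ up to isomorphism, and that $G$ is a direct factor of the normalized unit group $V(FG)$. This settles the isomorphism problem and the direct factor problem for commutative modular group algebras. We also determine the perfect fields $k$ for which $V(kG)/G$ is simply presented for every abelian $p$-group $G$. Over $\mathbb F_p$ this holds for reduced groups of countable length and fails at length $\omega_1$.

## 1. Introduction

Fix a prime $p$ and a field $F$ of characteristic $p$. An abelian group is *$p$-mixed* if its torsion subgroup is a $p$-group. Write $V(FG)$ for the group of units of augmentation $1$. The following questions are long-standing.

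1. If $G$ is a $p$-group, or more generally $p$-mixed, does $FG\cong FH$ imply $G\cong H$?
2. Is such a group $G$ a direct factor of $V(FG)$?
3. If $F$ is perfect and $G$ is an abelian $p$-group, is $V(FG)/G$ simply presented (for reduced $G$, totally projective)?

### Previous results

Question 1 was answered positively by Deskins [De] for finite abelian $p$-groups and by Berman [Be] for countable ones. May treated totally projective groups of countable length [M1], and then $p$-local Warfield groups, which include all totally projective $p$-groups [M2]. Ullery [U] treated $A_n(\mu)$-groups. Beers, Richman and Walker [BRW] showed that $\mathbb F_pG$ determines the socle of $G$ as a valued vector space. Further partial results appear in [M4], which I have not been able to consult. The survey [Ma, §3], which cites [M4], records that the general case is open even for abelian $p$-groups.

May answered Questions 2 and 3 positively for simply presented $p$-groups [M2], and for $p$-groups of cardinality at most $\aleph_1$ and length at most $\omega_1$ [M3]. Hill and Ullery [HU] extended this to direct sums of $p$-groups of cardinality at most $\aleph_1$. See [Da] for mixed groups under restrictions on size and length, and [H2] for more on Question 3.

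### New results

Let $O(G)$ be the subgroup of elements of finite order prime to $p$.

**Theorem A.** *If $G,H$ are abelian groups and $FG\cong FH$ as $F$-algebras, then $G/O(G)\cong H/O(H)$. In particular, the $p$-primary components of $G$ and $H$ are isomorphic. If $G$ is $p$-mixed, then $G\cong H$.*

**Theorem B.** *Every $p$-mixed abelian group $G$ is a direct factor of $V(FG)$.*

**Theorem C.** *Let $k$ be a perfect field of characteristic $p$, let $\wp(k)=\{a-a^p:a\in k\}$, and let $\mu$ be an ordinal. The following are equivalent.*

1. *$V(kG)/G$ is simply presented for every reduced abelian $p$-group $G$ of length at most $\mu$.*
2. *Either $\mu$ is countable or $\wp(k)=k$.*

All three are theorems of ZFC, with no restriction on cardinality or rank.

### Method

The strategy has parallels in the work of Freni and Matthews [FM] on valued o-minimal fields. They study extensions built by transfinite sequences of one-element steps, and classify them by their residues. They pass limit stages by maintaining "strong" partial constructions, which are closed under unions and can be enlarged by countable steps. They also show that uncountable well-ordered sets of values are what prevent intermediate extensions from being constructible.

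Here height plays the role of the valuation, Ulm factors play the role of residues, and an extension is constructible when its quotient is simply presented. The extension $G\le V(\mathbb F_pG)$ turns out to be an intermediate extension of a constructible one, namely $G\le V(\overline{\mathbb F}_pG)$. We prove Theorem A in the larger extension, by lifting a common complement from the residues. Theorem C is the analogue of the dichotomy in [FM].

No theorem of [FM] is used as an input. In abelian group theory, the one-step argument goes back to Kaplansky and Mackey, and the countable closure argument to Hill (see [Fu]). Theorem 3.1 is in the line of the cancellation theorems of Crawley [C] and Göbel and May [GM]. The other main tool is the integral logarithm of Oliver and Taylor [O, Chapter 6].

## 2. Conventions and quoted facts

Groups are written additively in Sections 2, 3 and 7. Tensor products without a subscript are over $\mathbb Z$.

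For an abelian group $V$, put $V_0=V$ and $V_{\alpha+1}=pV_\alpha$, take intersections at limits, and put $V_\infty=\bigcap_\alpha V_\alpha$. A *level* is an ordinal or $\infty$. Put $V_\alpha^+=V_{\alpha+1}$ for ordinal $\alpha$, and $V_\infty^+=0$.

The *height* $|v|$ of $v\ne0$ is the level $\alpha$ with $v\in V_\alpha\setminus V_\alpha^+$. The height of $0$ exceeds every level. The *Ulm factors* are the $\mathbb F_p$-spaces
$$U_\alpha(V)=V_\alpha[p]/V_\alpha^+[p].$$

A subgroup is *nice* if each of its cosets has an element of maximal height. A finite extension of a nice subgroup is nice, because each new coset is a finite union of old cosets.

A $p$-group is *simply presented* if it has a presentation in which every relation has the form $px=0$ or $px=y$. We use the following standard facts. For (F1)–(F3), see [Fu, §§81–83].

- **(F1)** A simply presented $p$-group $P$ has a family $\mathcal N$ of nice subgroups that contains $0$ and is closed under arbitrary sums, such that any $N\in\mathcal N$ and any countable subset of $P$ lie in some $N^*\in\mathcal N$ with $N^*/N$ countable. (For nonreduced $P$, add arbitrary subgroups of the divisible part to the members of such a family for a reduced complement.)
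- **(F2)** Direct sums and direct summands of simply presented $p$-groups are simply presented.
- **(F3)** A $p$-group $P$ with $P_{\omega_1}=0$ is simply presented if and only if it is a direct sum of countable groups.
- **(F4)** Let $P$ be a direct sum of countable reduced $p$-groups. If $K\le P$ has countable length and $K_\alpha=K\cap P_\alpha$ for all $\alpha$, then $K$ is a direct sum of countable groups [H1].

For an abelian $p$-group $G$, define the simply presented $p$-group
$$S(G)=\langle\,[g]\ (g\in G)\mid [0]=0,\ p[g]=[pg]\,\rangle .$$
Let $K(G)$ be the kernel of the map $S(G)\to G$, $[g]\mapsto g$.

## 3. Lifting a common complement from the residues

**Theorem 3.1.** *Let $V=G\oplus P=H\oplus P'$ be an abelian $p$-group, with $P$ and $P'$ simply presented. Put $Z_\alpha=U_\alpha(G)\cap U_\alpha(H)$ inside $U_\alpha(V)$. Suppose that, at every level,*
$$\dim U_\alpha(G)/Z_\alpha=\dim U_\alpha(H)/Z_\alpha .$$
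*Then there is a subgroup $D$ with $V=G\oplus D=H\oplus D$.*

*Proof.* Choose complements of $Z_\alpha$ in $U_\alpha(G)$ and in $U_\alpha(H)$. Take the graph of an isomorphism between them, and add a complement of $U_\alpha(G)+U_\alpha(H)$ in $U_\alpha(V)$. This gives a subspace $C_\alpha$ with
$$U_\alpha(V)=U_\alpha(G)\oplus C_\alpha=U_\alpha(H)\oplus C_\alpha .$$

For $D\le V$, let $\operatorname{res}_\alpha D$ be the image of $(D+V_\alpha^+)\cap V_\alpha[p]$ in $U_\alpha(V)$. Call $D$ *adapted* if $\operatorname{res}_\alpha D\subseteq C_\alpha$ for all $\alpha$. The zero subgroup is adapted, and so is the union of a chain of adapted subgroups.

Let $\pi:V\to P$ and $\pi':V\to P'$ be the projections. Steps 1 and 2 are stated for $\pi$ and hold symmetrically for $\pi'$.

**Step 1.** *If $D$ is adapted, then $|\pi d|=|d|$ for every $d\in D$. In particular, $\pi$ is injective on $D$.*

Induct on the order of $d\neq0$. Let $|d|=\alpha$, and suppose that $\pi d\in P_\alpha^+$. Then $\pi(pd)\in pP_\alpha^+$. By induction, $pd=py$ for some $y\in V_\alpha^+$. The element $w=d-y$ therefore represents a nonzero class in $\operatorname{res}_\alpha D\subseteq C_\alpha$. But $\pi w\in P_\alpha^+$, so this class also lies in $U_\alpha(G)$. This is a contradiction.

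**Step 2.** *Let $D$ be adapted, with $\pi D$ nice in $P$. Let $x\in P\setminus\pi D$ satisfy $px\in\pi D$. Then $D$ has a finite adapted extension whose image under $\pi$ contains $x$.*

Replace $x$ by an element of maximal height $\alpha$ in $x+\pi D$. Among such elements, choose one with $px\in pP_\alpha^+$ if possible. Write $px=\pi d$ with $d\in D$.

- *Case 1: $px\notin pP_\alpha^+$.* By Step 1, $d=py$ for some $y\in V_\alpha$. Put $v=y+(x-\pi y)$.
- *Case 2: $px\in pP_\alpha^+$.* By Step 1, $d=py$ for some $y\in V_\alpha^+$. Then $x-\pi y\in P_\alpha[p]$. Choose $g\in G_\alpha[p]$ so that the class of $w=x-\pi y+g$ lies in $C_\alpha$. Put $v=y+w$.

In both cases $v\in V_\alpha$, $pv=d$ and $\pi v=x$. We show that $D+\langle v\rangle$ is adapted.

Let $w'=iv+d'+y'\in V_\beta[p]$, with $i\in\mathbb Z$, $d'\in D$ and $y'\in V_\beta^+$. If $p\mid i$ or $\beta<\alpha$, the class of $w'$ lies in $\operatorname{res}_\beta D$. Otherwise, after multiplying by an integer prime to $p$, we may assume $i=1$ and $\beta\ge\alpha$.

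Now $x+\pi d'=\pi(w'-y')\in P_\beta$. Maximality of $|x|$ gives $\beta=\alpha=|x+\pi d'|$. Moreover,
$$p(x+\pi d')=-p\pi y'\in pP_\alpha^+ .$$
By the choice of $x$, we are in Case 2. Hence $w'-w=d'+(y+y')$ has its class in $\operatorname{res}_\alpha D$. So the class of $w'$ lies in $C_\alpha$.

**Step 3.** Choose families $\mathcal N,\mathcal N'$ for $P,P'$ as in (F1). Call $D$ *strong* if it is adapted, $\pi D\in\mathcal N$ and $\pi'D\in\mathcal N'$. Strong subgroups are closed under unions of chains, so there is a maximal one, $D$.

Suppose that $x\in P\setminus\pi D$. We construct adapted subgroups $D=D^0\le D^1\le\cdots$, each finite over $D$, and increasing sequences $N^n\in\mathcal N$ and $N'^n\in\mathcal N'$.

Given $D^n$, choose $N^n\supseteq\pi D^n\cup\{x\}$ and $N'^n\supseteq\pi'D^n$, countable over $\pi D$ and $\pi'D$ respectively. List coset representatives for these two countable quotients. Choose $D^{n+1}$ so that its projections contain the first $n$ entries of every list made so far. This takes finitely many applications of Step 2, for $\pi$ and for $\pi'$. Step 2 applies each time because the projections remain finite extensions of nice subgroups.

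The union of the $D^n$ is adapted and has projections $\bigcup N^n$ and $\bigcup N'^n$. It is therefore strong, which contradicts maximality. Thus $\pi D=P$, and symmetrically $\pi'D=P'$. By Step 1, $D$ is a common complement. ∎

## 4. The structure of the unit group

In this section $k$ is a perfect field of characteristic $p$, and $G$ is a multiplicative abelian $p$-group. Let $W=W(k)$ be the ring of Witt vectors, with Frobenius automorphism $\sigma$. Let $\varepsilon$ denote augmentation, and let $\mathcal I$ be the augmentation ideal of $WG$.

Every construction below is compatible with inclusions of finite subgroups. We may therefore assume in the proofs that $G$ is finite, and then take direct limits. For finite $G$, the ring $WG$ is $p$-adically complete, its ideals are closed, and the elements of $\mathcal I$ are topologically nilpotent. We have
$$V(kG)=(1+\mathcal I)/(1+p\mathcal I).$$

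Define a ring endomorphism $\Phi$ of $WG$ and an additive map $\rho:WG\to W\otimes G$ by
$$\Phi(ag)=\sigma(a)g^p,\qquad \rho(ag)=a\otimes g .$$
Then $\Phi(x)\equiv x^p\pmod p$, and $\rho(xy)=\varepsilon(x)\rho(y)+\varepsilon(y)\rho(x)$. Thus $\rho$ kills $\mathcal I^2$ and is a homomorphism on the multiplicative group $1+\mathcal I$.

The series
$$\Lambda(t)=p^{-1}\log(1+pt)\in t+t^2\mathbb Z_p[[t]]$$
has a compositional inverse over $\mathbb Z_p$, also when $p=2$. So $\Lambda$ permutes $\mathcal I$, and $\rho\Lambda=\rho$ on $\mathcal I$.

For $u\in1+\mathcal I$, write $u^p/\Phi(u)=1+py$ with $y\in\mathcal I$. The *integral logarithm* is
$$\Gamma(u)=p^{-1}\log\bigl(u^p/\Phi(u)\bigr)=\Lambda(y).$$
It is a homomorphism $1+\mathcal I\to\mathcal I$, natural in $G$, and it kills $G$. For $x\in\mathcal I$,
$$\Gamma(1+px)=(p-\Phi)\Lambda(x).\tag{1}$$

### An explicit retraction

Let $p^{e(g)}$ be the order of $g$. Define an additive map $\lambda:WG\to W\otimes G$ by
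$$\lambda(ag)=\sum_{i=0}^{e(g)-1}\sigma^i(a)\otimes g .$$
Choose a $\mathbb Z_p$-linear map $\ell:W\to\mathbb Z_p$ with $\ell(1)=1$. To obtain one, take an $\mathbb F_p$-basis of $k$ containing $1$. Every element of $W$ is uniquely a convergent $\mathbb Z_p$-linear combination of the Teichmüller lifts of this basis, and we let $\ell$ be the coefficient of $1$.

**Proposition 4.1.** *The formula*
$$r(u)=(\ell\otimes1)\bigl(\rho(\tilde u)-\lambda\Gamma(\tilde u)\bigr),$$
*where $\tilde u\in1+\mathcal I$ is any lift of $u$, defines a homomorphism $r:V(kG)\to\mathbb Z_p\otimes G=G$ that is the identity on $G$.*

*Proof.* For $g\ne1$ we have $e(g^p)=e(g)-1$. Hence
$$\lambda\bigl((p-\Phi)(ag)\bigr)=p\sum_{i=0}^{e(g)-1}\sigma^i(a)\otimes g-p\sum_{i=1}^{e(g)-1}\sigma^i(a)\otimes g=p\rho(ag).$$
For $g=1$ both ends vanish. So $\lambda\circ(p-\Phi)=p\rho$, and (1) gives
$$\lambda\Gamma(1+px)=p\rho\Lambda(x)=p\rho(x)=\rho(1+px).$$
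The homomorphism $\rho-\lambda\Gamma$ therefore kills $1+p\mathcal I$. It sends $g$ to $1\otimes g$. ∎

### The quotient by $G$

Put $Q=W/(1-\sigma)W$, so that $Q/pQ=k/\wp(k)$. The group $Q$ is torsion-free. Indeed, if $pa=(1-\sigma)b$, then $b=n+pb'$ for some $n\in\mathbb Z$ and $b'\in W$, and so $a=(1-\sigma)b'$.

For finite $k$, the next statement is essentially the abelian case of Oliver's exact sequence [O, Chapter 6]. We follow his induction for an arbitrary perfect field.

**Proposition 4.2.** *The following sequence, in which $\bar\rho$ is induced by $\rho$, is exact:*
$$1\to G\to1+\mathcal I\xrightarrow{\ \Gamma\ }\mathcal I\xrightarrow{\ \bar\rho\ }Q\otimes G\to0 .$$

*Proof.* We first show that $\bar\rho\Gamma=0$. With $y$ as in the definition of $\Gamma$,
$$p\rho\Gamma(u)=p\rho(y)=\rho\bigl(u^p/\Phi(u)\bigr)=p(1-\sigma)\rho(u).$$
So $\rho\Gamma(u)-(1-\sigma)\rho(u)$ is killed by $p$. Suppose that $p^N$ kills $G$, and lift $u$ along a surjection $G'=(\mathbb Z/p^{N+1})^n\to G$. Every element of $W\otimes G'$ killed by $p$ maps to zero in $W\otimes G$. Naturality gives $\rho\Gamma=(1-\sigma)\rho$, so $\bar\rho\Gamma=0$.

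Now induct on $|G|$, the trivial group being clear. Choose $z\in G$ of order $p$. Put $\bar G=G/\langle z\rangle$, $t=z-1$ and $\mathcal J=tWG$. Since $\Phi(\mathcal J)=0$, we have $\Gamma=\log$ on $1+\mathcal J$.

The equation $(1+t)^p=1$ gives $t^p=-pt\eta$, where $\eta\equiv1\pmod t$ is a unit. Hence $p\mathcal J^m=\mathcal J^{m+p-1}$ for $m\ge1$. It follows that, for $x\in\mathcal J^m$,
$$x^n/n\in\mathcal J^{\,mn-(p-1)v_p(n)}.$$
This exponent exceeds $m$ unless $n=1$ or $(m,n)=(1,p)$.

For $m\geq 2$, the logarithm therefore induces the identity on $\mathcal J^m/\mathcal J^{m+1}$. By completeness, it maps $1+\mathcal J^2$ bijectively onto $\mathcal J^2$.

The annihilator of $t$ is generated by $1+z+\dots+z^{p-1}$, so multiplication by $t$ identifies $k\bar G$ with $\mathcal J/\mathcal J^2$. On this quotient,
$$\log(1+ta)\equiv t(a-a^p)\pmod{\mathcal J^2}.$$
The map $a\mapsto a-a^p$ is bijective on the nilpotent augmentation ideal of $k\bar G$. On $k$ it has kernel $\mathbb F_p$ and cokernel $k/\wp(k)$.

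Consequently $\Gamma:1+\mathcal J\to\mathcal J$ has kernel of order $p$, which must be $\langle z\rangle$. Its cokernel is identified with $Q\otimes\langle z\rangle$ by $ta\mapsto\varepsilon(a)\otimes z$.

Apply the snake lemma to reduction modulo $\mathcal J$. By induction, $\ker\Gamma_{\bar G}=\bar G$. The subgroup $G\subseteq\ker\Gamma_G$ maps onto $\bar G$, so the connecting map vanishes. Thus $\ker\Gamma_G=G$, and
$$0\to Q\otimes\langle z\rangle\to\operatorname{coker}\Gamma_G\to Q\otimes\bar G\to0$$
is exact. Since $Q$ is torsion-free, the corresponding sequence with middle term $Q\otimes G$ is also exact. The map $\bar\rho$ between the two sequences is the identity on both ends, so it is an isomorphism in the middle. ∎

**Corollary 4.3.** *There are index sets $I,J$, with $|J|=\dim_{\mathbb F_p}k/\wp(k)$, such that*
$$V(kG)/G\cong S(G)^{(I)}\oplus K(G)^{(J)} .$$
*In particular, $V(kG)/G$ is simply presented if $\wp(k)=k$, for example if $k$ is algebraically closed.*

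*Proof.* By (1), $\Gamma(1+p\mathcal I)=(p-\Phi)\mathcal I$. The assignment
$$a(g-1)\mapsto\sigma^{e(g)}(a)\otimes[g]$$
induces an isomorphism $\mathcal I/(p-\Phi)\mathcal I\cong W\otimes S(G)$. Indeed, it turns $(p-\Phi)(a(g-1))$ into the defining relation $\sigma^{e(g)}(a)\otimes(p[g]-[g^p])$. Since $\sigma$ acts trivially on $Q$, Proposition 4.2 identifies $V(kG)/G$ with the kernel of the natural map
$$W\otimes S(G)\to Q\otimes G .$$

Choose elements $w_i\in(1-\sigma)W$, for $i\in I$, that reduce to a basis of $\wp(k)$. Add elements $w_j\in W$, for $j\in J$, so that the whole family reduces to a basis of $k$. For every $n$, the whole family is a basis of $W/p^nW$ over $\mathbb Z/p^n$, and the $w_j$ form a basis of $Q/p^nQ$. The map above thus becomes
$$S(G)^{(I)}\oplus S(G)^{(J)}\to G^{(J)},$$
which is zero on the first summand and the canonical map on the second. ∎

## 5. The residues of a group algebra

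Let $k$ be perfect and $A=kG$, where $G$ is any abelian group. Put $A_0=A$ and $A_{\alpha+1}=\{a^p:a\in A_\alpha\}$, and take intersections at limits and at $\infty$. Define
$$I_\alpha=A_\alpha\cap\ker\varepsilon,\qquad N_\alpha=\{a\in A_\alpha:a^p=0\},\qquad M_\alpha=N_\alpha/(I_\alpha N_\alpha+N_\alpha^+),$$
where $N_\alpha^+=N_{\alpha+1}$ for ordinal $\alpha$, and $N_\infty^+=0$. These $k$-spaces depend only on the augmented algebra $A$.

By induction, $A_\alpha=kG_\alpha$. The $p$-th power map on $kG_\alpha$ is the semilinear extension of $g\mapsto g^p$. Therefore
$$N_\alpha=\operatorname{span}_k\{(z-1)g:\ z\in G_\alpha[p],\ g\in G_\alpha\}.\tag{2}$$

For the rest of this section let $G$ be a $p$-group, and put $V=V(kG)$. Then $V_\alpha=1+I_\alpha$ and $V_\alpha[p]=1+N_\alpha$. Since $N_\alpha^2\subseteq I_\alpha N_\alpha$, the map $u\mapsto u-1$ induces a homomorphism
$$c:U_\alpha(V)\to M_\alpha .$$

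The next lemma is a form of the known argument that $kG$ determines the Ulm invariants of $G$ (compare [BRW]).

**Lemma 5.1.** *The map $c$ induces an isomorphism $k\otimes U_\alpha(G)\to M_\alpha$.*

*Proof.* It is onto by (2), because $(z-1)g\equiv z-1$ modulo $I_\alpha N_\alpha$.

Choose a transversal of $G_\alpha[p]$ in $G_\alpha$. Define a $k$-linear map $\theta:kG_\alpha\to k\otimes G_\alpha[p]$ by $\theta(bs)=1\otimes b$, for $b\in G_\alpha[p]$ and $s$ in the transversal. Then $\theta((z-1)g)=1\otimes z$. So $\theta$ kills $I_\alpha N_\alpha$ and maps $N_\alpha^+$ into $k\otimes G_\alpha^+[p]$. It therefore induces a left inverse. ∎

**Lemma 5.2.** *Suppose that $kG=kH$ as augmented algebras, with $G,H$ abelian $p$-groups. Let $B\le U_\alpha(G)$ and $B'\le U_\alpha(H)$ be subspaces such that $c(B)$ and $c(B')$ have the same $k$-span. Then*
$$\dim B/(B\cap U_\alpha(H))=\dim B'/(B'\cap U_\alpha(G)).$$

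*Proof.* Let $M$ be the common span. By Lemma 5.1, an element of $U_\alpha(G)$ whose image lies in $M$ belongs to $B$. Hence $B'\cap U_\alpha(G)=B\cap B'$. Symmetrically, $B\cap U_\alpha(H)=B\cap B'$. By Lemma 5.1 again, both dimensions equal the $k$-dimension of $M/\operatorname{span}_k c(B\cap B')$. ∎

**Proof of Theorem A for $p$-groups.** Extend scalars to $k=\overline F$, and identify $kG=kH$. Replacing each $h\in H$ by $h/\varepsilon(h)$, we may assume that the augmentations agree. Then $H\le V=V(kG)$ is also a $p$-group.

By Proposition 4.1 and Corollary 4.3, both $G$ and $H$ are direct factors of $V$ with simply presented complements. Lemma 5.2, applied to $B=U_\alpha(G)$ and $B'=U_\alpha(H)$, gives the hypothesis of Theorem 3.1. So $G$ and $H$ have a common complement $D$, and $G\cong V/D\cong H$. ∎

## 6. Mixed groups

As above, we may assume that $k=\overline F$ and that $kG=kH$ as augmented algebras.

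If $G$ is $p$-mixed, with torsion subgroup $T_G$, then the kernel of $kG\to k[G/T_G]$ is nil and the target is a domain. So $kG$ has no nontrivial idempotents.

For general $G$, it follows that the kernel of $kG\to k[G/O(G)]$ contains every idempotent of augmentation zero. This kernel is also generated by such idempotents, namely $1-|C|^{-1}\sum_{g\in C}g$ for finite $C\le O(G)$. It thus depends only on the augmented algebra, and $k[G/O(G)]=k[H/O(H)]$. In particular, $O(G)=1$ implies $O(H)=1$.

From now on, then, $G$ and $H$ are $p$-mixed.

### Passing to $p$-groups

Let $\mathfrak n$ be the nilradical of $kG$. A torsion-free abelian group is orderable, so its group algebra has only trivial units. Hence $G$ and $H$ have the same image $X$ in $kG/\mathfrak n=kX$. The kernels of the two maps onto $X$ are $T_G$ and $T_H$.

The group $1+\mathfrak n$ is a $p$-group. Every element of $G$ or $H$ therefore has a $p^n$-th power in $G\cap H$, for some $n$.

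Choose a free subgroup $E_0\le G\cap H$ with torsion quotient. Let $E/E_0$ be the prime-to-$p$ part of $(G\cap H)/E_0$. Then $E$ is torsion-free, and
$$\bar G=G/E,\qquad\bar H=H/E$$
are $p$-groups. We regard $T_G$ and $T_H$ as subgroups of $\bar G$ and $\bar H$, and $E$ as a subgroup of $X$.

Put $Y=X/E$. The natural surjections $q_G:\bar G\to Y$ and $q_H:\bar H\to Y$ have kernels $T_G$ and $T_H$. Since $E\cap T_G=E\cap T_H=1$, the natural maps give isomorphisms with the fibre products
$$G\cong\bar G\times_YX,\qquad H\cong\bar H\times_YX.\tag{3}$$
It suffices to find an isomorphism $\bar H\to\bar G$ over $Y$.

Let $L$ be an algebraic closure of the fraction field of $kX$, and let $\chi:kG\to L$ be the natural map. Form
$$A=L\otimes_{kE}kG,$$
with its natural map $\iota:kG\to A$. The element $\bar g=\chi(g)^{-1}\otimes g$ depends only on $gE$. These elements form a multiplicative group and an $L$-basis of $A$. The same holds for $H$. Thus
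$$A=L\bar G=L\bar H,\qquad\iota(g)=\chi(g)\bar g,\qquad\iota(h)=\chi(h)\bar h .$$
Both augmentations are $a\otimes b\mapsto a\chi(b)$. Put $V=V(A)$.

**Lemma 6.1.** *There is a retraction $r_G:V\to\bar G$ with $r_G(\iota(1+\mathfrak n))\subseteq T_G$. Likewise, there is a retraction $r_H:V\to\bar H$ with $r_H(\iota(1+\mathfrak n))\subseteq T_H$.*

*Proof.* Take an $\mathbb F_p$-basis of $k$ containing $1$. Its products with the elements of $X$ are independent over $\mathbb F_p$. Extend them to a basis of $L$, and use this basis to define $\ell:W(L)\to\mathbb Z_p$. Writing $\tau$ for the Teichmüller lift, we have
$$\ell\bigl(W(k)\tau(x)\bigr)=0\qquad(x\in X,\ x\ne1).\tag{4}$$
Let $r_G$ be the retraction of Proposition 4.1 for this $\ell$.

Let $u\in1+\mathfrak n$. For some finitely generated $G'\le G$, the element $u$ has a lift $1+y\in W(k)G'$ in which $y$ lies in the ideal $\mathfrak j$ generated by $\{z-1:z\in G'\cap T_G\}$. The image $\bar G'$ of $G'$ in $\bar G$ is finite. The ring homomorphism
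$$\tilde\iota:W(k)G'\to W(L)\bar G',\qquad ag\mapsto a\,\tau(\chi(g))\,\bar g,$$
lifts $\iota$ and commutes with $\Phi$. Put $\tilde u=\tilde\iota(1+y)$.

Let $\mathcal C$ be the $p$-adic closure of $\tilde\iota(\mathfrak j)$. It is a closed nonunital $\mathbb Z_p$-subalgebra of the augmentation ideal, so it is stable under power series in $t\mathbb Z_p[[t]]$. Since $W(k)G'/\mathfrak j$ is torsion-free,
$$(1+y)^p-\Phi(1+y)\in\mathfrak j\cap pW(k)G'=p\mathfrak j .$$
Hence $\tilde u^p/\Phi(\tilde u)\in1+p\mathcal C$. Both $\tilde u-1$ and $\Gamma(\tilde u)$ therefore lie in $\mathcal C$.

It remains to show that $(\ell\otimes1)\rho$ and $(\ell\otimes1)\lambda$ map $\mathcal C$ into $T_G$. These are additive maps to the finite $p$-group $\bar G'$, so they are continuous. It thus suffices to check the additive generators
$$a\,\tau(\chi(g))(\bar g\bar z-\bar g)\qquad(a\in W(k),\ g\in G',\ z\in G'\cap T_G).$$
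If $\chi(g)=1$, then $g$ and $gz$ lie in $T_G$, and so do both images. If $\chi(g)\ne1$, then $\chi(g)^{p^i}\ne1$ for all $i\ge0$, and both images are trivial by (4). ∎

**Proof of Theorem B.** Apply the construction with $H=G$. The map $r_G\iota:1+\mathfrak n\to T_G$ is a retraction. We have $V(kG)=G(1+\mathfrak n)$ and $G\cap(1+\mathfrak n)=T_G$. So the kernel of this retraction is a complement of $G$ in $V(kG)$. The resulting retraction $V(kG)\to G$ restricts to $V(FG)$. ∎

**Proof of Theorem A.** Given $h\in H$, choose $g\in G$ with $\chi(g)=\chi(h)$. Then $h/g\in1+\mathfrak n$ and $\bar h=\bar g\,\iota(h/g)$. Lemma 6.1 gives the first of the following identities, and the second follows by symmetry:
$$q_Gr_G|_{\bar H}=q_H,\qquad q_Hr_H|_{\bar G}=q_G.\tag{5}$$

Now write $V$ additively, and put
$$q=q_Gr_G,\qquad r'=r_H+r_Hr_G(1-r_H).$$
The map $r'$ is a retraction of $V$ onto $\bar H$. By (5),
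$$q_Hr'=q_Hr_H+q(1-r_H)=q .$$
Put $P=\ker r_G$ and $P'=\ker r'$. Then
$$\ker q=T_G\oplus P=T_H\oplus P'.\tag{6}$$
The groups $P\cong V/\bar G$ and $P'\cong V/\bar H$ are simply presented by Corollary 4.3, because $L$ is algebraically closed.

We verify the dimension condition of Theorem 3.1 for (6). Let $Z_\alpha=U_\alpha(T_G)\cap U_\alpha(T_H)$ inside $U_\alpha(\ker q)$. Let $B\le U_\alpha(\bar G)$ and $B'\le U_\alpha(\bar H)$ be the images of $U_\alpha(T_G)$ and $U_\alpha(T_H)$ in $U_\alpha(V)$.

The space $U_\alpha(T_H)/Z_\alpha$ is isomorphic to the image of $U_\alpha(T_H)$ in $U_\alpha(P)$ under $1-r_G$. This map factors through the projection $U_\alpha(V)\to U_\alpha(P)$, whose kernel is $U_\alpha(\bar G)$. Together with the same argument for $1-r'$, this gives
$$U_\alpha(T_H)/Z_\alpha\cong B'/(B'\cap U_\alpha(\bar G)),\qquad U_\alpha(T_G)/Z_\alpha\cong B/(B\cap U_\alpha(\bar H)).$$

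Since $G/T_G$ is torsion-free, $G_\alpha[p]=(T_G)_\alpha[p]$. For $z\in G_\alpha[p]$ and $g\in G_\alpha$, the element $\iota((z-1)g)$ lies in $N_\alpha(A)$ and has the same class in $M_\alpha(A)$ as $\chi(g)(\bar z-1)$. By (2), the $L$-span of $c(B)$ is therefore the $L$-span of the image of $N_\alpha(kG)$. This description depends only on the algebra $kG=kH$ and on $\iota$, so it also gives the $L$-span of $c(B')$. Lemma 5.2 now yields the dimension condition.

By Theorem 3.1, $\ker q=T_G\oplus D=T_H\oplus D$ for some $D$. The map $q$ restricts to the surjections $q_G$ and $q_H$, so
$$V=\bar G\oplus D=\bar H\oplus D .$$
Projection along $D$ is an isomorphism $\bar H\to\bar G$. It commutes with the maps to $Y$ because $q(D)=0$. By (3), $G\cong H$. ∎

## 7. Proof of Theorem C

### The groups $S(G)$ and $K(G)$

Every element of $S(G)$ has a unique *normal form* $\sum_{g\ne0}n_g[g]$ with $0\le n_g<p$. For existence, start with nonnegative coefficients and repeatedly replace $p[g]$ by $[pg]$. For uniqueness, reduce to finite $G$. The relation matrix is then triangular with diagonal entries $p$, so $|S(G)|=p^{|G|-1}$.

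Thus $S(G')\le S(G)$ whenever $G'\le G$. Also, normal forms of elements of $S(G')+S(G'')$ are supported in $G'\cup G''$.

Clearly $pS(G)=S(pG)$. We also have $pK(G)=K(pG)$. Indeed, if $ps\in K(pG)$ with $s\in S(G)$, then the image $z$ of $s$ lies in $G[p]$. So $s-[z]\in K(G)$ and $p(s-[z])=ps$. Using normal forms at limit ordinals, we obtain
$$S(G)_\alpha=S(G_\alpha),\qquad K(G)_\alpha=K(G_\alpha)=K(G)\cap S(G)_\alpha.\tag{7}$$

### (2) implies (1)

If $\wp(k)=k$, apply Corollary 4.3. If $G$ is reduced of countable length, then so is $S(G)$ by (7). By (F3), (F4) and (7), $K(G)$ is simply presented. Corollary 4.3 again gives the result.

### (1) implies (2)

By Corollary 4.3 and (F2), it suffices to find a reduced $p$-group $G$ of length $\omega_1$ for which $K(G)$ is not simply presented. As in [FM], the obstruction is an $\omega_1$-sequence of successively better approximations.

Let $\kappa=\beth_{\omega_1}$, so that $\kappa^{\aleph_0}=\kappa<\kappa^{\aleph_1}$. For $\alpha<\omega_1$, let $B^\alpha$ be a direct sum of $\kappa$ copies of a countable reduced $p$-group of length $\alpha+1$. Let $G$ be the torsion subgroup of $\prod_{\alpha<\omega_1}B^\alpha$. Then
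$$G_\beta=G\cap\prod_\alpha(B^\alpha)_\beta,$$
so $G$ is reduced of length $\omega_1$.

The subgroup $Z=\prod_\alpha(B^\alpha)_\alpha\le G[p]$ has cardinality $\kappa^{\aleph_1}$. Its subgroup $Z^0$ of countably supported elements has cardinality $\kappa$.

Suppose that $K=K(G)$ is simply presented. By (7) and (F3), $K=\bigoplus_{i\in\Omega}K^i$ with each $K^i$ countable and reduced. Closing off in $\omega$ steps gives a subgroup $G'\le G$ of cardinality $\kappa$, containing $Z^0$, such that
$$K(G')=\bigoplus_{i\in\Omega'}K^i$$
for some $\Omega'\subseteq\Omega$. Put $R=\bigoplus_{i\notin\Omega'}K^i$.

Choose $x\in Z\setminus G'$. For $\beta<\omega_1$, let $x_\beta\in Z^0$ be the truncation of $x$ to the coordinates below $\beta$. Then $x-x_\beta\in G_\beta$. Put
$$u_\beta=[x]-[x_\beta]-[x-x_\beta]\in K .$$
For $\beta<\gamma$,
$$u_\beta-u_\gamma=\bigl([x_\gamma]-[x_\beta]-[x_\gamma-x_\beta]\bigr)+\bigl([x_\gamma-x_\beta]+[x-x_\gamma]-[x-x_\beta]\bigr).$$
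The first bracket lies in $K(G')$, and the second lies in $K(G_\beta)=K_\beta$. So the components $y_\beta\in R$ of the $u_\beta$ satisfy $y_\beta-y_\gamma\in R_\beta$.

Let $\Delta_\beta$ be the finite set of indices $i$ for which the $i$-th coordinate of $y_\beta$ lies outside $(K^i)_\beta$. These sets increase with $\beta$. An increasing $\omega_1$-sequence of finite sets is eventually constant, so their union $\Delta$ is finite.

Choose $\gamma<\omega_1$ with $(K^i)_\gamma=0$ for all $i\in\Delta$. Let $y$ be the part of $y_\gamma$ supported on $\Delta$. Then $y-y_\beta\in R_\beta$ for all $\beta\ge\gamma$. Hence
$$[x]-y\in S(G')+S(G_\beta)\qquad(\gamma\le\beta<\omega_1).$$
Since $\bigcap_{\beta<\omega_1}G_\beta=0$, the normal form of $[x]-y$ is supported in $G'$. Applying the map $S(G)\to G$, which kills $y$, gives $x\in G'$. This contradicts the choice of $x$. ∎
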